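\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\wh}{\widehat}
\newcommand{\tphi}{\tilde{\phi}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\diag}{\mathrm{diag}}
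\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\title[Prasad's conjecture on Galois periods]{A counterexample and a correction to Prasad's conjecture on Galois periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E/F$ be a quadratic extension of $p$-adic fields. Prasad conjectured a formula for the dimension of the space of $G(F)$-invariant linear forms on each member of a generic $L$-packet of $G(E)$. We compute this dimension for every member of every tempered principal series packet when $G$ is quasi-split, simply connected and split by $E$. On the Galois side, we count the extensions of the $L$-parameter that normalize a Borel pair of its connected centralizer. The result disproves the conjecture for $\Spin_{2n+1}$, for all $n\geq3$ and all $E/F$, and leads to a corrected formulation.
\end{abstract}

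\maketitle
\tableofcontents

\section{Introduction}

Given a quadratic extension $E/F$ of $p$-adic fields and a quasi-split connected reductive $F$-group $G$, a \emph{Galois period} on an irreducible smooth representation $\pi$ of $G(E)$ is an element of
\[
\Hom_{G(F)}(\pi,\omega_G).
\]
Here $\omega_G$ is a character of order at most two defined by Prasad \cite{Pra}. Let $m(\pi)$ be the sum of the dimensions of these spaces over the pure inner forms of $G$ that become trivial over $E$. If $G$ is simply connected, there is only one such form and $\omega_G=1$, so that $m(\pi)=\dim\Hom_{G(F)}(\pi,\C)$.

Prasad proposed to compute $m(\pi)$ through base change from another quasi-split $E/F$-form $G^{\op}$ of $G$, the \emph{opposition group}. If $\phi$ is an $L$-parameter of $G_E$, an \emph{extension} of $\phi$ is an $L$-parameter $\tphi$ of $G^{\op}$ whose restriction to $W_E\times\SL_2$ is $\phi$. Their centralizers in $\wh G$ satisfy $S_{\tphi}\subset S_\phi$. We label the members $\pi_\rho$ of the packet of $\phi$ by $\rho\in\Irr(\pi_0(S_\phi))$, using a Whittaker character that is trivial on the $F$-points of a maximal unipotent subgroup.

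\begin{conjecture}[{\cite[Conjecture 2]{Pra}; see also \cite{Lu18,Lu20}}]\label{conj: prasad}
If the packet of $\phi$ is generic, then
\[
m(\pi_\rho)=\sum_{\tphi}\frac{\deg\BC(\tphi)}{d_0(\tphi)}\,\dim\rho^{S_{\tphi}},
\]
where $\tphi$ runs over the conjugacy classes of extensions of $\phi$.
\end{conjecture}

The positive integers $\deg\BC(\tphi)$ and $d_0(\tphi)$ are recalled in \S\ref{s: conjecture}. We mention some of the known results. For unitary periods on $\GL_n(E)$, the multiplicities of generic representations were determined in \cite{FLO} and \cite{BP22}. Special linear groups are treated in \cite{AP03,AP18,Lu18}, the group $\mathrm{GSp}_4$ in \cite{Lu20}, and the Steinberg representation of any group in \cite{BP18}. For general $G$, the papers \cite{Off,MO} give criteria for a parabolically induced representation to carry a period. These criteria do not say how the periods are distributed among its constituents.

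Our first result is that the conjecture fails, even as a criterion for the existence of a period.

\begin{theorem}[Corollary \ref{cor: spin}]\label{thm: introcounter}
Let $E/F$ be arbitrary and let $G$ be the split group $\Spin_{2n+1}$ with $n\geq3$. There is a tempered $L$-packet $\{\pi_1,\pi_{\sgn}\}$ of $G(E)$ such that $\sgn^{S_{\tphi}}=0$ for every extension $\tphi$ of its parameter, while $m(\pi_1)>0$ and
\[
m(\pi_{\sgn})=2^{n-1}-2^{\lfloor n/2\rfloor}>0.
\]
In particular, Conjecture \ref{conj: prasad} is false.
\end{theorem}

For $\Spin_7$ the two multiplicities are $7$ and $2$. Note that the contradiction persists if one changes the coefficients $\deg\BC/d_0$ or interchanges the two labels.

To describe the correct answer, we use the structure of $S_\phi$ as a disconnected reductive group. Fix a Borel pair $(T_\phi,B_\phi)$ of $S_\phi^\circ$. Then $\pi_0(S_\phi)=N_{S_\phi}(T_\phi,B_\phi)/T_\phi$, so this group acts on the finite set
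\[
\mc B_\phi:=\{\text{extensions of $\phi$ that normalize $(T_\phi,B_\phi)$}\}/\text{$T_\phi$-conjugacy}.
\]

\begin{theorem}[Theorem \ref{thm: main}]\label{thm: intromain}
Let $G$ be quasi-split, semisimple, simply connected and split over $E$. Let $\phi$ be the parameter of a unitary principal series of $G(E)$. Then for every $\rho\in\Irr(\pi_0(S_\phi))$ we have
\begin{equation}\label{eq: corrected}
m(\pi_\rho)=\dim\Hom_{\pi_0(S_\phi)}(\rho,\C[\mc B_\phi]).
\end{equation}
\end{theorem}

There is no restriction on $p$ or on ramification. By Frobenius reciprocity, the right-hand side of \eqref{eq: corrected} is a sum of dimensions of invariants of $\rho$ under the groups $S_{\tphi}\cap N_{S_\phi}(T_\phi,B_\phi)$. Such a group can have smaller image in $\pi_0(S_\phi)$ than $S_{\tphi}$ does, and this is what happens in Theorem \ref{thm: introcounter}. When $S_\phi$ is connected, the count of $\mc B_\phi$ reproduces Prasad's degrees (Appendix \ref{s: appendix}). We therefore propose the following replacement, which we prove only in the case of Theorem \ref{thm: intromain}.

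\begin{conjecture}
Formula \eqref{eq: corrected} holds for every quasi-split $G$ and every tempered $\phi$.
\end{conjecture}

We outline the proof. In \S\ref{s: construction}, we attach a normalized period to every parameter of $G^{\op}$ that normalizes a fixed maximal torus of $\wh G$ and sends $W_E$ into it. We show that these periods have no poles at unitary parameters and that the normalized intertwining operators permute them, with no signs. In \S\ref{s: multiplicity}, we use divided difference operators to compute the $G(F)$-coinvariants of the universal principal series near a unitary character, together with the action of the $R$-group.

Several ingredients come from earlier work. Before normalization, our periods are linear combinations of the intertwining periods of Lapid and Rogawski \cite{LR}. For open orbits and unitary periods on $\GL_n$, such combinations and their functional equations appear in \cite{FLO}. Sakellaridis \cite{Sak} computed functional equations on spherical varieties by Fourier transforms in rank one. The division into real, imaginary and complex roots on two dual sides follows the pattern of Vogan duality \cite{Vog}.

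Finally, Wan and Zhang \cite{WZ} have suggested combining the conjecture for Galois pairs with epsilon dichotomy to obtain multiplicity formulas for more general spherical varieties. Any such formula has to account for Theorem \ref{thm: intromain}.

\section{Preliminaries}\label{s: preliminaries}

We write $\tau$, or $x\mapsto\bar x$, for the nontrivial element of $\Gal(E/F)$, and $\eta$ for the associated quadratic character of $F^\times$. Fix $j\in E^\times$ with $\bar j=-j$ and a nontrivial character $\psi_F$ of $F$. Put $\psi_E=\psi_F\circ\mathrm{tr}$. Additive measures are self-dual. For $K\in\{F,E\}$ and a character $\xi$ of $K^\times$, let
\[
\gamma_K(\xi):=\gamma(0,\xi,\psi_K)=\int_K\xi(x)^{-1}\psi_K(x)\,dx
\]
be Tate's factor, the integral being a principal value continued meromorphically. It has no pole at a unitary $\xi$, and its only unitary zero is a simple zero at $\xi=1$.

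From now on, $G$ is as in Theorem \ref{thm: intromain} and $H:=G(F)$. Fix a Borel subgroup $B=TU$ over $F$. Let $\Sigma\supset\Sigma^+\supset\Delta$ be the roots, positive roots and simple roots over $E$, and let $W$ be the Weyl group over $E$. Let $\delta$ be the modulus character of $B(E)$, and let $\theta$ be the action of $\tau$ on $\mf a:=X^*(T)\otimes\C$ and on $W$.

Rescaling an $F$-splitting by $j$, we obtain embeddings $\iota_\alpha\colon\SL_2\to G_E$ for $\alpha\in\Delta$ with
\begin{equation}\label{eq: splitting}
\tau\bigl(\iota_\alpha\sm abcd\bigr)=\iota_{\theta\alpha}\sm{\bar a}{-\bar b}{-\bar c}{\bar d}.
\end{equation}
Put $x_\alpha(u)=\iota_\alpha\sm1u01$, $x_{-\alpha}(u)=\iota_\alpha\sm10u1$ and $n_\alpha=\iota_\alpha\sm01{-1}0$. Then $\tau(n_\alpha)=n_{\theta\alpha}^{-1}$. Let $n(w)$ be the product of the $n_\alpha$ along a reduced word for $w$. It is independent of the word, and it conjugates $\iota_\alpha$ to $\iota_{w\alpha}$ whenever $\alpha$ and $w\alpha$ are simple \cite[\S9.3]{Spr98}. The splitting and $\psi_E$ define a generic character $\psi_U$ of $U(E)$, which is trivial on $U(F)$ by \eqref{eq: splitting}.

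\subsection{Twisted involutions}\label{ss: twisted}

Let $\mc I=\{w\in W\mid\theta(w)=w^{-1}\}$, with the Bruhat order and the $W$-action $u*w=uw\theta(u)^{-1}$. For $w\in\mc I$, let $\vartheta=\vartheta_w:=w\theta$. This is an orthogonal involution of $\mf a$, and we let $V_w$ be its $(-1)$-eigenspace. We call a root $\beta$ \emph{real} if $\vartheta\beta=\beta$, \emph{imaginary} if $\vartheta\beta=-\beta$, and \emph{complex} otherwise. Put $\Sigma_w^\pm=\{\beta\in\Sigma^+\mid\pm\vartheta\beta\in\Sigma^+\}$.

\begin{lemma}\label{lem: bruhat}
If $w,w'\in\mc I$ and $V_w\subset V_{w'}$, then $w\leq w'$.
\end{lemma}

\begin{proof}
Let $V'=V_{w'}\cap V_w^\perp$. The element $\vartheta_{w'}\vartheta_w=w'w^{-1}$ of $W$ is $-1$ on $V'$ and $1$ on its orthogonal complement. Pointwise stabilizers in $W$ are generated by reflections, so if $w\neq w'$, then $V'$ contains a positive root $\beta$. We have $\vartheta_w\beta=\beta$. Hence $w^{-1}\beta=\theta\beta>0$ and $s_\beta w>w$. Moreover $s_\beta w\in\mc I$ and $V_{s_\beta w}=V_w\oplus\C\beta\subset V_{w'}$. We conclude by induction on $\dim V'$.
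\end{proof}

We put
\[
A_w=\{a\in T(E)\mid a\cdot w(\tau a)=1\},\qquad N_w(t)=t\cdot w(\tau t)^{-1}.
\]
Thus $A_w$ is the group of $F$-points of the form of $T_E$ on whose cocharacters $\tau$ acts by $-\vartheta$. The map $N_w\colon T(E)\to A_w$ is the norm, and its image is open of finite index.

\subsection{$S$-groups of principal series parameters}

Let $\mc X=\Hom(T(E),\C^\times)$, a disjoint union of complex tori with tangent space $\mf a$. Let $\chi\in\mc X$ be unitary, with parameter $\phi\colon W_E\to\wh T$. Then $\wh T$ is a maximal torus of $S_\phi^\circ$, and its roots there are the $\beta^\vee$ with $\beta$ in
\[
\Sigma_\chi=\{\beta\in\Sigma\mid\chi\circ\beta^\vee=1\}.
\]
Let $W^\circ$ be the Weyl group of $\Sigma_\chi$. We take $T_\phi=\wh T$ and let $B_\phi$ correspond to $\Sigma_\chi^+=\Sigma_\chi\cap\Sigma^+$. By the structure theory of disconnected reductive groups (see \cite[\S2.2]{BMO} and \cite{AHR}),
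\[
\pi_0(S_\phi)\cong R:=N_{S_\phi}(\wh T,B_\phi)/\wh T,\qquad \mathrm{Stab}_W(\chi)=W^\circ\rtimes R.
\]

\subsection{Parameters of the opposition group}

The group $\wh G$ is adjoint. Fix a splitting of it and define $\hat x_{\pm\alpha}$, $\hat n_\alpha$, $\hat n(w)$ as above. Let $c$ be the involution of $\wh G$ with $c(\hat x_{\pm\alpha}(u))=\hat x_{\mp\theta\alpha}(u)$ for $\alpha\in\Delta$. It acts on $\wh T$ by $-\theta$, and $c(\hat n_\alpha)=\hat n_{\theta\alpha}^{-1}$. By the definition of $G^{\op}$, the element $\tau$ acts on its dual group through the outer class of $c$. Since $\wh G$ is adjoint, we may take ${}^LG^{\op}=\wh G\rtimes\{1,c\}$.

Let $\mc Y$ be the set of $\wh T$-conjugacy classes of parameters $W_F\to{}^LG^{\op}$ that normalize $\wh T$ and send $W_E$ into $\wh T$. The group $W$ acts on $\mc Y$ by conjugation, and restriction to $W_E$ is an equivariant map $\mc Y\to\mc X$. We have $\mc Y=\coprod_{w\in\mc I}\mc Y_w$, where a parameter has \emph{type} $w$ if $W_F\smallsetminus W_E$ acts on $\wh T$ by $-\vartheta_w$.

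For $w\in\mc I$, the element $c_w:=\hat n(w)c$ has square $1$ and acts on $\wh T$ by $-\vartheta_w$. So $\wh T\rtimes\{1,c_w\}$ is the $L$-group of the torus $A_w$, and the Langlands correspondence for tori gives
\[
\mc Y_w=\Hom(A_w,\C^\times).
\]
We write $(w,\sigma)$ for the point given by a character $\sigma$. Its image in $\mc X$ is $\sigma\circ N_w$. The map $\mc Y_w\to\mc X$ is a homomorphism with finite kernel. Its image $\mc X_w$ is a closed subgroup with tangent space $V_w$.

\begin{lemma}\label{lem: dualaction}
Let $\alpha\in\Delta$, $s=s_\alpha$ and $y=(w,\sigma)$.
\begin{enumerate}
\item If $\alpha$ is real or complex, then $sy=(s*w,\sigma\circ s)$.
\item If $\alpha$ is imaginary, then $sy=(w,(\sigma\circ s)\cdot(\eta\circ\alpha))$. Moreover, $y$ acts on the root space of $\alpha^\vee$ by the character $(\sigma\circ\alpha^\vee)\eta$ of $F^\times$.
\end{enumerate}
\end{lemma}

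\begin{proof}
Suppose $\alpha$ is complex. By symmetry we may assume $\vartheta\alpha>0$. Then $\ell(s*w)=\ell(w)+2$, so $\hat n_\alpha c_w\hat n_\alpha^{-1}=\hat n_\alpha\hat n(w)\hat n_{\theta\alpha}c=c_{s*w}$.

If $\alpha$ is real, then $c_w$ conjugates $\hat x_{\pm\alpha}(u)$ to $\hat x_{\mp\alpha}(u)$. If $\alpha$ is imaginary, then it is real for $sw<w$ and $c_w=\hat n_\alpha c_{sw}$. So $c_w$ conjugates $\hat x_{\pm\alpha}(u)$ to $\hat x_{\pm\alpha}(-u)$, which gives the last assertion. In both cases
\[
\hat n_\alpha c_w\hat n_\alpha^{-1}=\hat n_\alpha^2c_w=\alpha(-1)c_w,
\]
where $\alpha$ is viewed as a cocharacter of $\wh T$. In the real case this equals $\alpha(i)c_w\alpha(i)^{-1}$, so the factor $\alpha(-1)$ is a coboundary. In the imaginary case it contributes the parameter of $\eta\circ\alpha$.
\end{proof}

\subsection{Review of normalized intertwining operators}\label{ss: fourier}

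We use the Fourier transforms of \cite{BK}. Let $\mc S=C_c^\infty(U(E)\backslash G(E))$, with $T(E)$ acting by $(L_tf)(g)=\delta(t)^{-1/2}f(tg)$. We regard smooth $T(E)$-modules as quasi-coherent sheaves on $\mc X$. The fiber of $\mc S$ at $\chi$ is the normalized principal series $I(\chi)$.

Let $\alpha\in\Delta$, let $P$ be the corresponding parabolic subgroup of $G_E$ of semisimple rank one, and let $P'$ be its derived group. For $g\in G(E)$ and $h\in\SL_2(E)$ with bottom row $v$, put $f_g(v)=f(\iota_\alpha(h)g)$. This identifies $U(E)\backslash G(E)$ with the complement of the zero section in a symplectic plane bundle over $P'(E)\backslash G(E)$. Let $\mc S_\alpha\supset\mc S$ be the space of compactly supported locally constant functions on the whole bundle. The fiberwise transform
\[
(\mc F\Psi)(v)=\int_{E^2}\Psi(v')\psi_E(v_1v_2'-v_2v_1')\,dv'
\]
defines a $G(E)$-equivariant involution $\mc F_\alpha$ of $\mc S_\alpha$ with $\mc F_\alpha L_t=L_{s_\alpha t}\mc F_\alpha$. The substitution $v'=(-x,-xu)$ gives
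\begin{equation}\label{eq: fourier}
(\mc F_\alpha f)(g)=\int_E\int_E(L_{\alpha^\vee(1/x)}f)(n_\alpha x_\alpha(u)g)\,\psi_E(x)\,du\,dx.
\end{equation}
So $\mc F_\alpha$ induces on $I(\chi)$ the standard intertwining integral multiplied by $\gamma_E(\chi\circ\alpha^\vee)$. These are the Whittaker-normalized operators of \cite{KS}. They satisfy the braid relations and preserve the Jacquet integral formed with $\psi_U$. If $\chi\circ\alpha^\vee=1$, then $\mc F_\alpha$ is the identity on $I(\chi)$, since $\Psi$ and $\mc F\Psi$ have the same integral over each $E$-line through $0$.

On $\mc S_\alpha/\mc S$, the operator $L_{\alpha^\vee(b)}$ is the scalar $|b|_E^{-1}$. Let $\mc S'$ be the localization of $\mc S$ obtained by inverting, on each component of $\mc X$, the regular functions with no unitary zero. Then $\mc S_\alpha$ has the same localization, so the $\mc F_\alpha$ define a semilinear action of $W$ on $\mc S'$. For unitary $\chi$, the resulting action of $R$ gives $\C[R]\cong\mathrm{End}_{G(E)}I(\chi)$ and
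\begin{equation}\label{eq: packet}
I(\chi)=\bigoplus_{\rho\in\Irr(R)}\rho\boxtimes\pi_\rho
\end{equation}
(see \cite{Key,KS}). This is the $L$-packet of $\phi$ with its labeling.

\section{Review of the conjectural multiplicity formula}\label{s: conjecture}

In Conjecture \ref{conj: prasad}, $\BC$ is the restriction map from the variety of classes of parameters of $G^{\op}$ to that of $G_E$. It is a finite map, and $\deg\BC(\tphi)$ is its local degree at $\tphi$. The number $d_0(\tphi)$ is the index of the image of $\pi_0(S_{\tphi})$ in $\pi_0(S_\phi)^{\Gal(E/F)}$. To disprove the conjecture, we need only its consequence
\begin{equation}\label{eq: necessary}
m(\pi_\rho)\neq0\quad\Longrightarrow\quad\rho^{S_{\tphi}}\neq0\ \text{ for some extension $\tphi$.}
\end{equation}

\subsection{Statement of main theorem}

In the notation of \S\ref{s: preliminaries}, the set $\mc B_\phi$ consists of the points $(w,\sigma)\in\mc Y$ over $\chi$ such that $-\vartheta_w$ preserves $\Sigma_\chi^+$.

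\begin{theorem}\label{thm: main}
For every unitary character $\chi$ of $T(E)$, the space of coinvariants $I(\chi)_H$ is isomorphic to $\C[\mc B_\phi]$ as a representation of $R$. Consequently,
\[
\dim\Hom_{G(F)}(\pi_\rho,\C)=\dim\Hom_R(\rho,\C[\mc B_\phi])\qquad(\rho\in\Irr(R)).
\]
\end{theorem}

\begin{remark}
Permutation representations are self-dual, so it does not matter whether $\rho$ or its dual is used in \eqref{eq: packet}. The choice of a generic character trivial on $U(F)$ does not matter either. Any two are conjugate under $T_{\mathrm{ad}}(F)$, which normalizes $H$.
\end{remark}

\begin{example}
Let $G=\SL_2$ and let $\chi=\nu\circ N_{E/F}$ have order two, so that $R=W$. There are two points of type $s_\alpha$ over $\chi$, namely $\nu$ and $\nu\eta$, and $R$ acts on them by inversion. There is one point of type $1$ if $\nu^2=1$, and none if $\nu^2=\eta$. So $(m(\pi_1),m(\pi_{\sgn}))$ is $(3,0)$ in the first case and $(1,1)$ in the second. This agrees with \cite{AP03,Lu18}.
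\end{example}

\subsection{The counterexample}

Let $G=\Spin_{2n+1}$ be split. Then $G^{\op}=G$, and we view parameters as homomorphisms to $\wh G=\mathrm{PGSp}_{2n}(\C)$. Let $z\in\wh G$ be the class of $\diag(1_n,-1_n)$, whose eigenspaces are complementary Lagrangians. Choose a quadratic character $\nu\neq1,\eta$ of $F^\times$. Let $\phi_0\colon W_F\to\{1,z\}$ be the corresponding homomorphism, and put $\phi=\phi_0|_{W_E}$. The image of $\phi$ is $\{1,z\}$.

The group $S_\phi$ consists of the elements that preserve or interchange the two Lagrangians. It has two components, and $S_\phi^\circ=\GL_n(\C)/\{\pm1\}$. The nontrivial element $r\in R$ acts on $\wh T=(\C^\times)^n/\{\pm1\}$ by
\[
r(t_1,\dots,t_n)=(t_n^{-1},\dots,t_1^{-1}).
\]

\begin{corollary}\label{cor: spin}
\begin{enumerate}
\item For every extension $\tphi$ of $\phi$, the map $S_{\tphi}\to\pi_0(S_\phi)$ is surjective.
\item Put $k=\lfloor n/2\rfloor$. Let $e=1$ if $n$ is odd and $e=2$ if $n$ is even. Then
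\[
m(\pi_1)=2^{n-1}+2^k+e,\qquad m(\pi_{\sgn})=2^{n-1}-2^k.
\]
\end{enumerate}
In particular, \eqref{eq: necessary} fails for $n\geq3$.
\end{corollary}

\begin{proof}
The extensions of $\phi$ are the maps equal to $\phi_0$ on $W_E$ and to $x\phi_0$ outside $W_E$, where $x\in S_\phi$ and $x^2=1$. The centralizer of such an extension is $Z_{S_\phi}(x)$. If $x\notin S_\phi^\circ$, then $x$ itself maps to the nontrivial component. If $x\in S_\phi^\circ$, we may conjugate it into $\wh T[2]$. It then commutes with any representative of $-1\in W$, and such a representative interchanges the Lagrangians. This proves (1).

We have $\mc B_\phi=\wh T[2]\sqcup\mc B'$, where $\mc B'$ is the set of $\wh T$-classes of involutions in the coset $r\wh T$. This coset contains the involution $\sm0JJ0$, with $J$ the antidiagonal permutation matrix. Hence $|\mc B'|$ is the number of components of $\{t\in\wh T\mid t\,r(t)=1\}$. That group is defined by $t_i=\epsilon t_{n+1-i}$ for a common sign $\epsilon$, so $|\mc B'|=e$. The group $R$ acts trivially on $\mc B'$, because each $x\in r\wh T$ represents $r$ and commutes with itself.

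The $2^n$ elements of $\wh T[2]$ are the classes of $t$ and $it$ with $t\in\{\pm1\}^n$. Such a class is fixed by $r$ exactly when reversing $t$ gives $\pm t$. There are $2^{k+1}$ such vectors $t$, hence $2^{k+1}$ fixed classes and $2^{n-1}-2^k$ free orbits. By Theorem \ref{thm: main}, $m(\pi_1)$ is the number of all orbits in $\mc B_\phi$, and $m(\pi_{\sgn})$ is the number of free orbits.
\end{proof}

\section{The construction of the periods}\label{s: construction}

\subsection{Orbital integrals}

Let $X=\{x\in G(E)\mid x\tau(x)=1\}$, with the action $g\cdot x=gx\tau(g)^{-1}$. Since $H^1(F,G)=1$, we have $X=G(E)/H$. The Bruhat decomposition gives cells $X(w)=X\cap B(E)wB(E)$ for $w\in\mc I$. The union $X(\leq w)$ of the $X(w')$ with $w'\leq w$ is closed.

Every $U(E)$-orbit in $X$ meets the normalizer of $T$ (see \cite[\S4]{LR}), and it does so in one point by the Bruhat decomposition. Since $\tau(n(w))=n(w)^{-1}$ for $w\in\mc I$, the orbits in $X(w)$ are represented by the elements $an(w)$ with $a\in A_w$.

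For a locally closed $B(E)$-stable subset $Z\subset X$, put
\[
\mc S(Z)=C_c^\infty\bigl(U(E)\backslash\{g\in G(E)\mid g\cdot1\in Z\}\bigr).
\]
Then $\mc S(Z)_H\cong C_c^\infty(Z)_{U(E)}$. As $U(E)$-coinvariants are exact, a decomposition of $Z$ into an open and a closed part gives a short exact sequence of these spaces.

Let $n=an(w)=g\cdot1$. Put $\tau_n=\mathrm{Int}(n)\circ\tau$, and let $G_n=gHg^{-1}$ be its group of fixed points, with the Haar measure transported from $H$. The group $U_n=U(E)\cap G_n$ is the group of $F$-points of a form of the unipotent group with roots $\Sigma_w^+$. We give it the measure $|\omega_w|_E^{1/2}$, where $\omega_w$ is the volume form defined by a Chevalley basis attached to the $\iota_\alpha$. Define
\begin{equation}\label{eq: orbital}
O_w(f)(a)=\delta(a)^{-1/4}\int_{U_n\backslash G_n}f(hg)\,dh.
\end{equation}
Conjugation by $t\in T(E)$ scales $|\omega_w|_E^{1/2}$ by $\delta(t\cdot w(\tau t))^{1/4}$. It follows that
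\begin{equation}\label{eq: equivariance}
O_w(L_tf)(a)=O_w(f)(N_w(t)a).
\end{equation}
The group $B(E)$ has finitely many orbits on $X(w)$, all of them open. So integration along orbits gives an isomorphism $O_w\colon\mc S(X(w))_H\to C_c^\infty(A_w)$. Taking the Mellin transform
\begin{equation}\label{eq: mellin}
P_w(f)(\sigma)=\int_{A_w}O_w(f)(a)\sigma(a)^{-1}\,da,
\end{equation}
we identify $\mc S(X(w))_H$ with the direct image on $\mc X$ of the structure sheaf of $\mc Y_w$.

The quotient $\mc S(X(\leq w))_H/\mc S(X(w))_H$ is supported on $\bigcup_{w'<w}\mc X_{w'}$. By Lemma \ref{lem: bruhat}, this set contains no component of $\mc X_w$. Therefore $P_w$ extends uniquely to a $T(E)$-equivariant map from $\mc S(X(\leq w))_H$ to rational functions on $\mc Y_w$. Its values are regular away from the preimages of the $\mc X_{w'}$ with $w'<w$. Composing with restriction to $X(\leq w)$, we obtain $P_w$ on $\mc S_H$, and hence on $\mc S'_H$.

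\subsection{Computations in rank one}\label{ss: rankone}

Fix $\alpha\in\Delta$, put $s=s_\alpha$, and let $P$ be as in \S\ref{ss: fourier}. The set $\mc I$ is partitioned into pairs $w_-<w_+$ of two kinds.
\begin{itemize}
\item The root $\alpha$ is real for $w_-$ and imaginary for $w_+=sw_-$.
\item The root $\alpha$ is complex for both, $w_+=s*w_-$, and $\ell(w_+)=\ell(w_-)+2$.
\end{itemize}
No element of $\mc I$ lies strictly between $w_-$ and $w_+$. Indeed, in the second case the only elements of $W$ between them are $sw_-$ and $w_-\theta(s)$, which are not in $\mc I$.

Fix a pair and put $Z=X(w_-)\cup X(w_+)$. Both $Z$ and $X(\leq w_+)$ are stable under $P(E)$, and the first is open in the second. Define $\mc S_\alpha(Z)\supset\mc S(Z)$ by adding the zero section. The transform $\mc F_\alpha$ acts on $\mc S_\alpha(Z)$.

The set $Z$ consists of the $F$-points of one orbit of $\mathrm{Res}_{E/F}P$, so the orbits of $P'(E)$ in $Z$ are closed. Consequently, for $f\in\mc S_\alpha(Z)$, all integrations along the base of the plane bundle below are over compact sets. The descriptions along the fibers will show that \eqref{eq: orbital} converges for $w=w_\pm$.

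\begin{proposition}\label{prop: rankone}
Let $f\in\mc S_\alpha(Z)$, $w\in\{w_-,w_+\}$ and $a\in A_w$.
\begin{enumerate}
\item If $\alpha$ is real, then $O_w(\mc F_\alpha f)(a)=O_w(f)(sa)$.
\item If $\alpha$ is imaginary, put $K(f)(a)=\int_FO_w(f)(\alpha^\vee(t)^{-1}a)\psi_F(t)\,dt$. Then
\[
K(\mc F_\alpha f)(a)=\eta(\alpha(a))K(f)(sa).
\]
The Mellin transform of $K(f)$ converges for $|\mathrm{Re}(\sigma\circ\alpha^\vee)|<1$, and there it equals $\gamma_F(\sigma\circ\alpha^\vee)P_w(f)(\sigma)$.
\item If $\alpha$ is complex and $w=w_-$, there is a constant $C>0$, independent of $f$ and $a$, such that
\[
O_{w}(\mc F_\alpha f)(a)=C\int_EO_{w_+}(L_{\alpha^\vee(1/x)}f)(sa)\,\psi_E(x)\,dx.
\]
\end{enumerate}
\end{proposition}

In the proof and afterwards, we use the following observation. Suppose that $f\in\mc S_\alpha(Z)$ and that the integral \eqref{eq: mellin} converges absolutely on an open subset of $\mc Y_w$. Then it agrees there with the rational function $P_w(f)$. Indeed, both are $T(E)$-equivariant and $H$-invariant. They agree after $f$ is multiplied by a regular function on $\mc X$ that is not identically zero on the given component of $\mc X_w$.

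\begin{proof}
Write $n=an(w)=g\cdot1$. In cases (1) and (2), $\tau_n$ preserves $\iota_\alpha(\SL_2(E))$, which we identify with $\SL_2(E)$. We let $J$ be its group of fixed points.

(1) Here $\alpha(a)$ has norm one, say $\alpha(a)=\bar b/b$. By \eqref{eq: splitting},
\[
\tau_n\sm{p}{q}{v_1}{v_2}=\sm{\bar p}{-\alpha(a)\bar q}{-\alpha(a)^{-1}\bar v_1}{\bar v_2}.
\]
So the bottom rows of elements of $J$ are the nonzero vectors of the $F$-plane $\Pi=bjF\oplus F$. Thus \eqref{eq: orbital} is computed by integrating $f_{hg}$ over $\Pi$ and then integrating over $h\in(G_n\cap P'(E))\backslash G_n$.

The plane $\Pi$ is its own annihilator for the pairing $\psi_E(b^{-1}(v_1v_2'-v_2v_1'))$. The self-dual Fourier transform for this pairing is an involution, so it preserves the integral over $\Pi$. This transform is $\Psi\mapsto|b|_E^{-1}(\mc F\Psi)(b^{-1}\,\cdot\,)$, which is the action of $L_{\alpha^\vee(b)}\mc F_\alpha$ on the fiber. Applying this to $\mc F_\alpha f$ gives
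\[
O_w(\mc F_\alpha f)(a)=O_w(L_{\alpha^\vee(b)}f)(a).
\]
We conclude by \eqref{eq: equivariance}, since $N_w(\alpha^\vee(b))a=\alpha^\vee(b/\bar b)a=sa$.

(2) Here $\kappa:=\alpha(a)\in F^\times$. From $n(w)=n_\alpha n(sw)$ we get $\tau_n(h)=D\,{}^t\bar h^{-1}D^{-1}$ with $D=\diag(-\kappa,1)$. Hence
\[
h\cdot n=(hD\,{}^t\bar h)D^{-1}n.
\]
If $h$ has bottom row $v$, then the lower right entry of the Hermitian matrix $hD\,{}^t\bar h$ is
\[
q(v)=v_2\bar v_2-\kappa v_1\bar v_1.
\]
When $q(v)=t\neq0$, we can choose $h$ with bottom row $v$ so that this matrix is diagonal. Then $h\cdot n=\alpha^\vee(t)^{-1}n$. Conjugation by $h$ carries $U_n$ to $U_{h\cdot n}$. It preserves the measures, since $\SL_2$ has no nontrivial algebraic character.

The matrices $\sm{\bar v_2}{\kappa\bar v_1}{v_1}{v_2}$ form a quaternion algebra with reduced norm $q$, and $J$ is its group of elements of norm one. So $dv$ disintegrates along $q$ as $|t|_F\,dt$ times a Haar measure on $J$. Put $\varphi_f(t)=O_w(f)(\alpha^\vee(t)^{-1}a)$. Since $\delta(\alpha^\vee(t))^{1/4}=|t|_F$, we obtain
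\[
\varphi_f(t)\,dt=q_*(\Psi\,dv),\qquad\varphi_{\mc F_\alpha f}(t)\,dt=q_*(\mc F\Psi\,dv).
\]
Here $\Psi\in C_c^\infty(E^2)$ is a constant multiple of the integral of $f_{hg}$ over representatives $h$ of $JU_n\backslash G_n$.

For $x\in F^\times$, Weil's formula \cite{Wei} states that, as distributions in $u'$,
\[
\int_E\psi_F(xu\bar u)\psi_E(uu')\,du=\lambda\,\eta(x)|x|_F^{-1}\psi_F(-u'\bar u'/x),
\]
where $\lambda$ is a constant with $\lambda^2=\eta(-1)$. Apply it in the two coordinates, with coefficients $-\kappa x$ and $x$. Writing $\hat\varphi(x)=\int\varphi(t)\psi_F(xt)\,dt$, we find
\begin{equation}\label{eq: weil}
\hat\varphi_{\mc F_\alpha f}(x)=\eta(\kappa)\,|\kappa x^2|_F^{-1}\,\hat\varphi_f\bigl(1/(\kappa x)\bigr).
\end{equation}
We have $K(f)(\alpha^\vee(x)a)=|x|_F\hat\varphi_f(x)$ and $sa=\alpha^\vee(\kappa)^{-1}a$. So the case $x=1$ of \eqref{eq: weil} is the asserted identity.

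The functions $O_w(f)$ and $K(f)$ are invariant under an open subgroup and compactly supported modulo $\alpha^\vee(F^\times)$. Their Mellin transforms are therefore finite sums of Tate integrals of functions $\varphi_f$ and $\hat\varphi_f$. The function $\hat\varphi_f$ is bounded, and it is $O(|x|_F^{-2})$ by \eqref{eq: weil} applied to $\mc F_\alpha f$. This gives convergence in the stated strip. It also shows that $\varphi_f$ and $\hat\varphi_f$ are bounded and integrable. So Tate's functional equation applies for $0<\mathrm{Re}(\sigma\circ\alpha^\vee)<1$, and the last assertion follows by analytic continuation.

(3) Put $\beta=\vartheta\alpha$ and $n'=n_\alpha\cdot n=(sa)n(w_+)$. We have $\Sigma_{w_+}^+=s(\Sigma_w^+\smallsetminus\{\alpha,\beta\})$. So the $\alpha$-coordinate $u\colon U_n\to E$ is surjective with kernel $n_\alpha^{-1}U_{n'}n_\alpha$. On $U_n$, the $\beta$-coordinate is $\pm\beta(a)\bar u$. The quotient measure is therefore a fixed positive multiple of
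\[
|\beta(a)|_E^{1/2}\,du=|\alpha(a)|_E^{-1/2}\,du.
\]
Insert \eqref{eq: fourier} into \eqref{eq: orbital}. The integrals over $u$ and over $U_n\backslash G_n$ combine into a fixed positive multiple of $|\alpha(a)|_E^{1/2}$ times the integral over $U_{n'}\backslash G_{n'}$. Since $\delta(a)^{-1/4}|\alpha(a)|_E^{1/2}=\delta(sa)^{-1/4}$, the formula follows.
\end{proof}

\subsection{Properties of the normalized periods}

\begin{definition}
Let $y\in\mc Y_w$ have image $\chi_y\in\mc X$. For an imaginary root $\beta$, let $\xi_\beta$ be the character of $F^\times$ by which $y$ acts on the root space of $\beta^\vee$. Put
\[
\Gamma(y)=\prod_{\substack{\beta\in\Sigma_w^-\\ \text{imaginary}}}\gamma_F(\xi_\beta\eta)\prod_{\substack{\{\beta,-\vartheta\beta\}\subset\Sigma_w^-\\ \text{complex}}}\gamma_E(\chi_y\circ\beta^\vee).
\]
For $f\in\mc S'_H$, let $\Lambda(f)$ be the rational function on $\mc Y$ that equals $\Gamma\cdot P_w(f)$ on $\mc Y_w$.
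\end{definition}

The two roots of a complex pair give Galois conjugate characters, so they give the same factor. The function $\Gamma$ is regular at unitary points and is not identically zero on any component.

\begin{proposition}\label{prop: equivariant}
For a suitable choice of Haar measures on the groups $A_w$, the map $\Lambda$ is $W$-equivariant.
\end{proposition}

\begin{proof}
We first show that for $\alpha\in\Delta$, $s=s_\alpha$ and $w\in\mc I$, there is $C(s,w)>0$ with
\begin{equation}\label{eq: functional}
\Lambda(\mc F_\alpha f)(sy)=C(s,w)\Lambda(f)(y)\qquad(y\in\mc Y_w).
\end{equation}
Let $w_-<w_+$ be the pair containing $w$. Both sides depend only on the restriction of $f$ to $X(\leq w_+)$. By Lemma \ref{lem: bruhat}, no cell of $X(\leq w_+)$ outside $Z$ contributes at a generic point of $\mc X_w$. So we may take $f\in\mc S_\alpha(Z)$.

Write $\Gamma=\Gamma_\alpha\Gamma^\alpha$, where $\Gamma_\alpha$ is the factor involving $\alpha$ if $\alpha\in\Sigma_w^-$, and is $1$ otherwise. The reflection $s$ maps $\Sigma_w^-\smallsetminus\{\alpha,-\vartheta\alpha\}$ onto the corresponding set for $s*w$. Hence $\Gamma^\alpha(sy)=\Gamma^\alpha(y)$, and it suffices to prove \eqref{eq: functional} with $\Gamma_\alpha$ in place of $\Gamma$.

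We take Mellin transforms in Proposition \ref{prop: rankone} and compare with Lemma \ref{lem: dualaction}. If $\alpha$ is real, then $\Gamma_\alpha=1$ and part (1) gives the claim. If $\alpha$ is imaginary, then $\Gamma_\alpha=\gamma_F(\sigma\circ\alpha^\vee)$ and part (2) gives the claim, since the same character $\eta\circ\alpha$ appears there and in Lemma \ref{lem: dualaction}.

If $\alpha$ is complex, we may assume $w=w_+$ because $\mc F_\alpha^2=1$. We may then take $f\in\mc S(X(w_+))$. Since $O_{w_+}(f)$ is invariant under an open subgroup, the integral in part (3) can be restricted to a fixed large ball. For $\mathrm{Re}(\chi_y\circ\alpha^\vee)<1$, its Mellin transform then converges absolutely and gives
\[
P_{w_-}(\mc F_\alpha f)(sy)=C'\gamma_E(\chi_y\circ\alpha^\vee)P_{w_+}(f)(y),\qquad C'>0.
\]
This proves \eqref{eq: functional}.

Iterating, we get constants $C(u,w)>0$ with $\Lambda(uf)(uy)=C(u,w)\Lambda(f)(y)$ for all $u\in W$. As $\Lambda$ is nonzero on each $\mc Y_w$, they form a $1$-cocycle of $W$ with values in $\mathbb R_{>0}^{\mc I}$. This group is uniquely divisible, so the cocycle is a coboundary. Rescaling the measures removes it.
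\end{proof}

\begin{proposition}\label{prop: regular}
For every $f\in\mc S'_H$, the function $\Lambda(f)$ is regular at all unitary points of $\mc Y$.
\end{proposition}

\begin{proof}
We treat $\mc Y_w$ by induction on $\ell(w)$. If some complex simple root $\alpha$ has $\vartheta\alpha<0$, then $s_\alpha*w$ is shorter and Proposition \ref{prop: equivariant} applies.

Otherwise, let $\Delta'$ be the set of imaginary simple roots and $W'$ its Weyl group, with longest element $w_0'$. The involution $\vartheta$ is $-1$ on the span of $\Delta'$, and it sends the other simple roots to positive roots outside this span. So $w_0'\vartheta$ preserves $\Sigma^+$, which means that $w=w_0'$. Any $w'<w$ in $\mc I$ is then $uw$ for an involution $u\neq1$ of $W'$, and $V_{w'}=V_w\cap\mf a^u$.

Suppose that an irreducible polar divisor $\mc D\subset\mc Y_w$ of $\Lambda(f)$ contains a unitary point. Then $\mc D$ lies in the preimage of some $\mc X_{uw}$. By dimension, $u$ is a reflection and $\mc D$ is a component of that preimage. The group $W'$ fixes $w$, so by Proposition \ref{prop: equivariant} we may assume $u=s_\alpha$ with $\alpha\in\Delta'$.

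Since $\mc D$ is a coset of a subtorus, its unitary points are Zariski dense. Choose a unitary $y\in\mc D$ that lies over no other $\mc X_{w'}$ with $w'<w$. After localization at $\chi_y$, the class of $f$ in $\mc S(X(\leq w))_H$ comes from $\mc S(Z)_H$, where $Z=X(s_\alpha w)\cup X(w)$. By Proposition \ref{prop: rankone}(2), $\Gamma_\alpha P_w(f)$ is regular at $y$. So is $\Gamma^\alpha$, and we have a contradiction.
\end{proof}

The last property is immediate from the construction.

\begin{lemma}\label{lem: triangular}
Let $\mc J\subset\mc I$ be closed upwards, let $\Omega=\bigcup_{w\in\mc J}X(w)$, and let $f\in\mc S(\Omega)_H$. If $w\notin\mc J$, then $\Lambda(f)$ vanishes on $\mc Y_w$. If $w$ is minimal in $\mc J$, then on $\mc Y_w$ it is $\Gamma$ times the regular function attached to the image of $f$ under the surjection $\mc S(\Omega)_H\to\mc S(X(w))_H$. \qed
\end{lemma}

\section{The multiplicity formula}\label{s: multiplicity}

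\subsection{Setup}

Fix a unitary $\chi$. Let $\mc O=\C[[\mf a]]$ be the completed local ring of $\mc X$ at $\chi$. Put $\mc O_0=\mc O^{W^\circ}$, with maximal ideal $\mf m_0$. Let $I$ be the base change of $\mc S$ to $\mc O$. It is torsion free and has a semilinear action of $W^\circ\rtimes R$ commuting with $G(E)$. Put
\[
N=I_H,\qquad M=N^{W^\circ},\qquad d=\prod_{\beta\in\Sigma_\chi^+}\beta^\vee\in\mc O,\qquad\partial=d^{-1}\sum_{u\in W^\circ}\det(u)\,u.
\]

\begin{lemma}\label{lem: descent}
The operator $\partial$ preserves $I$ and induces a map $N\to M$ with $\partial(dm)=|W^\circ|m$ for $m\in M$. Moreover, $I(\chi)_H\cong M/\mf m_0M$ as representations of $R$.
\end{lemma}

\begin{proof}
Let $\beta\in\Sigma_\chi$. Conjugating $\beta$ to a simple root by $W$ and using \S\ref{ss: fourier}, we see that $s_\beta$ acts trivially on $I(\chi')$ for all $\chi'$ near $\chi$ with $\chi'\circ\beta^\vee=1$. Hence $(1-s_\beta)/\beta^\vee$ preserves $I$. Together with $\mc O$, these operators generate $\mathrm{End}_{\mc O_0}(\mc O)$, which is a matrix algebra over $\mc O_0$ containing $\partial$ (see \cite{Dem}). By Morita equivalence, $I=\mc O\otimes_{\mc O_0}I^{W^\circ}$. Taking $H$-coinvariants gives $N=\mc O\otimes_{\mc O_0}M$, and the assertions follow.
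\end{proof}

Let $\mc Y_\chi$ be the finite set of points of $\mc Y$ over $\chi$. They are unitary. If $y\in\mc Y_\chi$ has type $w$, its completed local ring is $\mc O_y=\C[[V_w]]$. By Propositions \ref{prop: equivariant} and \ref{prop: regular}, we get an $\mc O$-linear and $W^\circ\rtimes R$-equivariant map
\[
\Lambda\colon N\longrightarrow\bigoplus_{y\in\mc Y_\chi}\mc O_y.
\]
This map is injective. To see it, apply Lemma \ref{lem: triangular} successively to the sets $\{w\mid\ell(w)\geq k\}$, noting that $\Gamma$ is nonzero in each domain $\mc O_y$.

\subsection{Description of the invariants}

If $w$ is the type of a point of $\mc Y_\chi$, then $-\vartheta_w$ preserves $\Sigma_\chi$. We call such a type, and its points, \emph{regular} if $d|_{V_w}\neq0$. We call the type \emph{based} if $-\vartheta_w$ preserves $\Sigma_\chi^+$.

The vector $v_\chi=\sum_{\beta\in\Sigma_\chi^+}\beta$ is fixed by $R$ and satisfies $d(v_\chi)\neq0$. It lies in $V_w$ for every based $w$, so based types are regular. Conversely, if $w$ is regular, then $-\vartheta_w$ fixes a point of some open chamber of $\Sigma_\chi$. So $w$ is $W^\circ$-conjugate to a based type. This based type is unique: if $w$ and $w'$ are based and conjugate, then $\vartheta_{w'}\vartheta_w$ lies in $W^\circ$ and preserves $\Sigma_\chi^+$, so it is trivial.

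For based $w$, let $\mc B_w\subset\mc Y_\chi$ be the set of points of type $w$, and let $W^w$ be the centralizer of $\vartheta_w$ in $W^\circ$. Then $\mc B_\phi=\coprod\mc B_w$, and
\begin{equation}\label{eq: Mprime}
M':=\Bigl(\bigoplus_{y\text{ regular}}\mc O_y\Bigr)^{W^\circ}=\bigoplus_{w\text{ based}}M'_w,\qquad M_w'=\bigl(\C[\mc B_w]\otimes\C[[V_w]]\bigr)^{W^w}.
\end{equation}

\begin{lemma}\label{lem: levi}
Let $w$ be based and $h\in\bigoplus_{y\in\mc B_w}\mc O_y$. There is $f\in N$ such that $\Lambda(f)$ equals $dh$ at the points of type $w$ and vanishes at the points of any other type $w'$ with $\dim V_{w'}\leq\dim V_w$.
\end{lemma}

\begin{proof}
Up to sign, $d$ does not depend on the positive system. So by Proposition \ref{prop: equivariant}, we may prove the conclusion after conjugating $(\chi,w)$ by an element of $W$. We may thus assume that a generic real vector of $V_w$ is dominant for $\Sigma^+$.

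The roots orthogonal to this vector are the real roots. They form the root system of a standard Levi subgroup $L$, and $\vartheta_w$ changes the sign of every other root. Hence $w=w_Lw_0$, where $w_L$ and $w_0$ are the longest elements of $W_L$ and $W$. The elements $w'\geq w$ are those of $W_Lw$. Since $W_L$ fixes $V_w$ pointwise, every $w'>w$ in $\mc I$ satisfies $V_{w'}\supsetneq V_w$.

Now apply Lemma \ref{lem: triangular} to $\mc J=\{w'\in\mc I\mid w'\geq w\}$. It remains to check that $\Gamma$ divides $d$ in $\mc O_y$ for $y$ of type $w$. The factor of $\Gamma$ attached to $\beta$ is a unit unless $\beta\in\Sigma_\chi$. If it is not a unit, then it is a unit times $\beta^\vee|_{V_w}$. This gives the divisibility.
\end{proof}

\begin{proposition}\label{prop: invariants}
The map $\Lambda$, followed by projection to the regular points, is an $R$-equivariant isomorphism of $\mc O_0$-modules $M\to M'$.
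\end{proposition}

\begin{proof}
Suppose that $m\in M$ maps to zero. Since $d$ is zero in $\mc O_y$ for non-regular $y$, we have $\Lambda(dm)=0$. So $dm=0$, and $|W^\circ|m=\partial(dm)=0$.

For surjectivity, let $h\in M_w'$ and choose $f$ as in Lemma \ref{lem: levi}. At regular points $d$ is not a zero divisor, so there
\[
\Lambda(\partial f)=d^{-1}\sum_{u\in W^\circ}\det(u)\,u\Lambda(f).
\]
The component of this element in $M'_w$ is $|W^w|h$. Its component in $M'_{w'}$ is zero for every other based $w'$ with $\dim V_{w'}\leq\dim V_w$. By descending induction on $\dim V_w$, the image contains each $M_w'$.
\end{proof}

\subsection{Proof of main theorem}\label{ss: proof}

We use the following result of Springer \cite[\S6]{Spr74}. Suppose that an automorphism of finite order normalizes a finite reflection group and fixes a regular vector. Then its centralizer in that group acts faithfully on its fixed space as a reflection group, and every invariant polynomial for this action is the restriction of an invariant of the whole group.

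\begin{proof}[Proof of Theorem \ref{thm: main}]
For based $w$, apply Springer's result to $-\vartheta_w$, $W^\circ$ and $v_\chi$. It shows that
\[
Q_w:=\C[[V_w]]/\mf m_0\C[[V_w]]
\]
is the coinvariant algebra of the reflection group $W^w$. By Lemma \ref{lem: descent}, Proposition \ref{prop: invariants} and \eqref{eq: Mprime},
\[
I(\chi)_H\cong\bigoplus_{w\text{ based}}(\C[\mc B_w]\otimes Q_w)^{W^w}.
\]
The group $R$ permutes the summands as it permutes the based types. Let $R_w$ be the stabilizer of $w$. It suffices to identify the summand of $w$ with $\C[\mc B_w]$ as a representation of $R_w$.

The orbit $W^wv_\chi\subset V_w$ is free and is stable under $R_w$. Its ring of functions, filtered by degree, has associated graded ring $Q_w$. So $Q_w\cong\C[W^wv_\chi]$ as representations of the finite group $W^w\rtimes R_w$. The summand of $w$ is therefore the space of $W^w$-equivariant maps $W^wv_\chi\to\C[\mc B_w]$. Evaluation at $v_\chi$ identifies this space with $\C[\mc B_w]$, and it commutes with $R_w$ because $R_w$ fixes $v_\chi$.

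Thus $I(\chi)_H\cong\C[\mc B_\phi]$. The formula for each $\pi_\rho$ follows from \eqref{eq: packet}.
\end{proof}

\appendix
\section{Interpretation of the degree in the connected case}\label{s: appendix}

We keep the notation of \S\ref{s: multiplicity} and write $\mf s_\phi$ and $\mf s_{\tphi}$ for the Lie algebras of the centralizers. Up to conjugacy, the parameters near $\tphi$ are its unramified twists by $\exp(\mf s_{\tphi})$. So the completed local ring of the variety of parameters at $\tphi$ is $\C[[\mf s_{\tphi}]]^{S_{\tphi}}$, and the length of the fiber of $\BC$ at $\tphi$ is
\[
\deg\BC(\tphi)=\dim\Bigl(\C[\mf s_{\tphi}]^{S_{\tphi}}\otimes_{\C[\mf s_\phi]^{S_\phi}}\C\Bigr).
\]
We take this as the meaning of the local degree.

\begin{proposition}
If $S_\phi$ is connected, then $|\mc B_\phi|=\sum_{\tphi}\deg\BC(\tphi)$. Thus, for $G$ as in Theorem \ref{thm: intromain}, Conjecture \ref{conj: prasad} holds for the irreducible unitary principal series.
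\end{proposition}

\begin{proof}
An extension $\tphi$ acts on $S_\phi$ by an automorphism of order at most two, so it preserves a Borel pair \cite[Theorem 7.5]{Ste}. We may therefore assume that it gives a point $y\in\mc B_w$. Since $v_\chi\in V_w$, the centralizer of $V_w$ in $S_\phi$ is $\wh T$, and $V_w$ is a Cartan subalgebra of $\mf s_{\tphi}$.

By conjugacy of Cartan subalgebras, two points of $\mc B_\phi$ that are conjugate under $S_\phi$ are conjugate under the normalizer of $\wh T$. So the points of $\mc B_\phi$ in the class of $\tphi$ form the orbit $W^wy$. Let $W_y$ be the stabilizer of $y$ in $W^w$, which is the image of the normalizer of $V_w$ in $S_{\tphi}$. Chevalley restriction gives $\C[\mf s_{\tphi}]^{S_{\tphi}}=\C[V_w]^{W_y}$. This ring is free of rank $[W^w:W_y]$ over $\C[V_w]^{W^w}$, which is the image of $\C[\mf s_\phi]^{S_\phi}$ by \S\ref{ss: proof}. Hence $\deg\BC(\tphi)=|W^wy|$. Summing over $\tphi$ proves the formula. The last assertion follows from Theorem \ref{thm: main}, since $d_0(\tphi)=1$.
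\end{proof}

\end{document}
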